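\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{ques}[subsection]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\tv}{\tilde{v}_2}
\newcommand{\tw}{\tilde{w}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{A growth rate for the order of every stable stem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cokernel of $J$ in the $n$th stable stem has order at
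least $\exp(c\,n^{1/5})$ for every large $n$.  The same bound holds for
the number of smooth structures on the $n$-sphere.  The proof uses the
motivic weight to rule out Adams--Novikov differentials on a
four-parameter family of classes.  At each large prime $p$ this family
occupies a fixed positive proportion of the stems of size about $p^5$.
\end{abstract}

\maketitle

\section{Introduction}

Serre showed that the stable stems $\pi_n$ are finite for $n>0$, and it
is natural to ask how large they are.  Burklund \cite{Bu} proved the
upper bound $\log\log|\pi_n|=O((\log n)^3)$, and he conjectured that
this is the true rate of growth.  By the work of Kervaire and Milnor
\cite{KM}, the same question for the cokernel of $J$ is the main part of
the problem of counting smooth structures on $S^n$
\cite[Question 1.5]{WX}.

Lower bounds have mostly come from periodic families, and these are
large only in special degrees.  The image of $J$ is large when $n+1$ is
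highly composite.  Oka's divided $\beta$-elements give $p$-ranks of size
$\log\log n$ along a sparse sequence of stems; see \cite{O} and the
discussion in \cite{Bu}.  The $v_2$-periodic families of \cite{BHHM} and
\cite{BBQ} show that $\coker J_n$ is non-zero in more than half of all
dimensions.  These results do not decide whether $|\pi_n|$ tends to
infinity.  We show that it does, at a rate that is valid for every $n$.

\begin{thm}
\label{th:main}
There are constants $c_1,c_2>0$ such that, for every large $n$, at least
$c_1n^{1/5}/\log n$ of the primes between $c_2n^{1/5}$ and $2c_2n^{1/5}$
divide the order of $\coker J_n$.  Consequently, for some $c_3>0$ and
every large $n$,
\[ |\coker J_n|\geq \exp(c_3\,n^{1/5}). \]
\end{thm}

Let $\Theta_n$ be the group of homotopy $n$-spheres.  The quotient
$\Theta_n/bP_{n+1}$ is a subgroup of index at most $2$ in $\coker J_n$
\cite{KM}, so we obtain the following.

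\begin{cor}
There is a constant $c_4>0$ such that every sphere $S^n$ of large
dimension has at least $\exp(c_4\,n^{1/5})$ smooth structures that are
pairwise non-diffeomorphic and do not bound parallelizable manifolds.
\end{cor}

The prime must be allowed to grow with $n$.  So we need elements at the
prime $p$ that occupy a proportion of the stems which does not shrink as
$p$ grows.  The familiar families are too thin for this.  For example,
the products $\beta_1^c\beta_m$ with $c<p$ reach about one stem in $p$.
Our main result at a single prime is as follows.  Put $q=2p-2$.

\begin{thm}
\label{th:family}
There are constants $0<\delta<\epsilon$ for which the following holds at
every large prime $p$.  Let $i\in\{0,1\}$, and let $c,e,m,u$ be integers
with
\[ 3\leq e\leq c-2,\qquad c\leq \delta p,\qquad 2\leq m\leq \delta p,
\qquad \epsilon p^2/100\leq u\leq \epsilon p^2. \]
Set $s=2c+5+i$ and $T=(e-c+1)+(m-1)(p+1)+up(p+1)$.  Then $\pi_{qT-s}$
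contains a non-zero $p$-primary element of Adams--Novikov filtration $s$.
\end{thm}

\medskip

Dugger and Isaksen \cite{DI} observed that a classical differential must
vanish if its motivic counterpart has no target of the correct weight.
Their argument does not apply to our classes as it stands, because the
sphere has too many possible targets.  Those targets involve high powers
of the May generators $b_{10}$, $b_{11}$ and $b_{20}$.  We therefore cone
off these three classes motivically, each in its own weight.  On the
resulting complex $K$ the weight excludes every differential in a long
range.  It follows that a class on the sphere survives if it comes from
a complex built out of $K$ in not too many layers
(Theorem~\ref{th:survive}).

Most of the paper is the algebra needed to find such classes and to
prove that they are non-zero.  We invert $v_2$ but keep a bound on the
degrees of cochains.  Two polynomial generators $b_{20}$ and $b_{30}$
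then remain, although they would disappear without the bound.  The
second of these makes $h_1b_{20}$ vanish, and this is why our classes
come from $K$.

\begin{remark}
Theorem~\ref{th:main} falls far short of the growth conjectured in
\cite{Bu}, and it says nothing about a fixed prime.  We have not
estimated any of the constants.
\end{remark}

\begin{remark}
Several tools are borrowed.  Iterated cones on the $b_{ij}$ appear in
the work of Palmieri \cite{Pa} and Krause \cite{Kr}.  The tower built
from $K\wedge DK$ is the one used by Hopkins and Smith \cite{HS}.  Our
May filtration is a variant of Ravenel's filtration on the Morava
stabilizer algebra, and our polynomial coefficients resemble his method
of descent \cite[Chapters 6 and 7]{R}.  Passing to characteristic zero
by treating all large primes at once follows \cite{BSS}.
Equidistribution of the base $p$ digits of a fixed integer was applied
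to binomial coefficients in \cite{GR} and \cite{MRSTT}.
\end{remark}

\subsection{Organization of the paper}
Section~\ref{se:back} recalls the facts that we quote, and
Section~\ref{se:cocycles} writes down some cocycles.  In
Section~\ref{se:May} we set up a May spectral sequence, which is used in
Section~\ref{se:comp} to compute $\Ext$ in a range.
Section~\ref{se:diffs} contains the motivic argument.
Theorems~\ref{th:family} and~\ref{th:main} are proved in
Section~\ref{se:appl}.

\subsection{Notation and terminology}
The prime $p$ is always large, and constants implied by $O(-)$ do not
depend on $p$.
\begin{enumerate}
\item $A_j=BP_*/(p,v_1^j)$ and $A_\infty=BP_*/p$.
\item The \emph{degree} of an element is its internal degree divided by
$q$.  Thus $v_k$ and $t_k$ have degree $1+p+\cdots+p^{k-1}$.
\item The \emph{residue} of an element is the integer of least absolute
value that is congruent to its degree modulo $p+1$.
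\item $H^{s,T}(M)=\Ext^{s,qT}_{BP_*BP}(BP_*,M)$ for a comodule or a
complex of comodules $M$.  Tensor products of complexes are derived.
\item $V=v_2^p$.  This element is invariant in $A_j$ for $j\leq p$.
\item $W(x_1,\ldots,x_k)=\bigl(\sum x_i^p-(\sum x_i)^p\bigr)/p$, and
$b(x)=W(x\otimes 1,1\otimes x)$.
\end{enumerate}

\section{Background}
\label{se:back}

\subsection{The cobar complex}
\label{se:formulas}
We compute $H^*(M)$ with the cobar complex.  For a comodule algebra this
is a cosimplicial commutative ring.  Juxtaposition of named cochains
denotes the cup product.  Put
\[ h_0=t_1,\qquad h_1=t_1^p,\qquad h_2=t_1^{p^2},\qquad
b_0=dh_1/p,\qquad b_1=dh_2/p. \]
The ideal $(p^2,v_1^p)$ is invariant, so there is a Bockstein $\delta_0$
on $H^*(A_p)$.  It is a derivation, with $\delta_0v_1=h_0$ and
$\delta_0h_2=b_1$.  Put $\theta=\delta_0V$.  This class is represented
by $-W(v_2,v_1t_1^p)$, which is divisible by $v_1$.

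The following formulas come from \cite[Section 4.3]{R}.  Modulo $p$,
\[ dv_2=v_1h_1-v_1^ph_0,\qquad dt_2=-h_0h_1-v_1b_0. \]
Modulo $(p,v_1^p)$,
\begin{equation}
\label{eq:v3}
dv_3=v_2h_2+v_1t_2^p-Vh_0-v_1\theta.
\end{equation}
Modulo $(p,v_1)$,
\begin{align*}
\eta_Rv_4&=v_4+v_2t_2^{p^2}+v_3t_1^{p^3}-t_1\eta_R(v_3)^p-V^pt_2,\\
\Delta t_3&=\textstyle\sum_k t_k\otimes t_{3-k}^{p^k}+v_2b(t_1^p),\\
\Delta t_4&=\textstyle\sum_k t_k\otimes t_{4-k}^{p^k}
+v_2W(t_2\otimes 1,t_1\otimes t_1^p,1\otimes t_2)^p+v_3b(t_1^{p^2}).
\end{align*}

\subsection{Motivic spectra}
We work over $\C$, and we leave $p$-completion out of the notation.  Call
a motivic spectrum \emph{finite} if it is built from finitely many
spheres $S^{n,w}$ with $w$ divisible by $p-1$.  We quote the following
from \cite{GWX}, \cite{Ps} and \cite{Le}.

\begin{thm}
There is an exact symmetric monoidal functor $Y\mapsto\bar Y$ from
finite motivic spectra to complexes of $BP_*BP$-comodules, with natural
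isomorphisms
\[ \pi_{n,w}(Y/\tau)\cong \Ext^{2w-n,2w}_{BP_*BP}(BP_*,\bar Y). \]
For the sphere, a class that lifts to $\pi_{n,w}(S^{0,0})$ is a permanent
cycle in the classical Adams--Novikov spectral sequence.
\end{thm}

Here is the weight argument in the form that we need.

\begin{lemma}
\label{le:lift}
Let $Y$ be finite and $x\in H^{s,T}(\bar Y)$.  If
$H^{s+1+kq,T+k}(\bar Y)=0$ for all $k\geq 1$, then $x$ lifts to
$\pi_{*,*}(Y)$.
\end{lemma}

\begin{proof}
Regard $x$ as an element of $\pi_{n,w}(Y/\tau)$.  The obstruction lies in
$\pi_{n-1,w+1}(Y)$.  For $w'>w$ the group $\pi_{n-1,w'}(Y/\tau)$
vanishes, by hypothesis if $p-1$ divides $w'$ and by sparseness
otherwise.  So the obstruction is divisible by every power of $\tau$.
But $\pi_{n-1,w'}(Y)=0$ for large $w'$, by Morel's connectivity theorem
\cite{Mo}.
\end{proof}

\section{Some cocycles}
\label{se:cocycles}

The formula for $dt_2$ shows that
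\[ w=\bigl(d(t_2^p)+h_1h_2+v_1^pb_1\bigr)/p \]
is an integral cochain.  Since $p^2$ divides $d(v_1^p)$, we have
\begin{equation}
\label{eq:dw}
dw=b_0h_2-h_1b_1 \pmod p.
\end{equation}

Next, $\zeta_0=Vt_2+v_2(t_2^p-t_1^{p^2+p})-v_3t_1^p$ is a cocycle modulo
$(p,v_1)$.  It is $v_2^{p+1}$ times the class $\zeta_2$ of \cite{MRW}.
Its pointwise power $\zeta_0^p$ is a cocycle modulo $(p,v_1^p)$.  Put
\[ \zeta=V^{-p-1}\zeta_0^p,\qquad Z=V^{-p}\delta_0(\zeta_0^p), \]
of degrees $0$ and $p^2+p$.  Modulo $(p,v_1)$ we have
\begin{equation}
\label{eq:zeta}
v_2\zeta_0^p-V^p\zeta_0=d(Vv_4-v_3^{p+1}),\qquad
\delta_0(\zeta_0^p)=b(\zeta_0).
\end{equation}
The first identity is a direct substitution in
Section~\ref{se:formulas}.  For the second, lift the identity
$\Delta\zeta_0=\zeta_0\otimes 1+1\otimes\zeta_0$ and raise it to the
$p$th power.

\subsection{Polynomial coefficients}
Make $A_j[z]$ into a comodule algebra by setting $dz=h_1$.  Let $N_r$ be
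the subcomodule of polynomials of $z$-degree at most $r$.  The
derivation $\partial=d/dz$ is a comodule map that lowers degrees by $p$.
For $r<p$ the sequence $0\to A_j\to N_r\to N_{r-1}\to 0$ is exact, and it
gives an exact sequence
\begin{equation}
\label{eq:les}
H^*(N_r)\xrightarrow{\ \partial\ } H^*(N_{r-1})
\xrightarrow{\ \kappa\ } H^{*+1}(A_j)\longrightarrow H^{*+1}(N_r).
\end{equation}
The maps $\kappa$ are compatible as $r$ varies.  Up to sign they are
$H^*(A_j)$-linear, and $\kappa(1)=h_1$.  For $j\leq p$ there are cocycles
\[ \tv=v_2-v_1z,\qquad g=t_2^p+zh_2, \]
with $\partial\tv=-v_1$, $\partial g=h_2$ and $\tv^p=V$.  By
\eqref{eq:v3}, their classes satisfy
\begin{equation}
\label{eq:rho}
v_1g+\tv h_2=Vh_0+v_1\theta.
\end{equation}

\begin{lemma}
\label{le:parts}
Let $M$ be a perfect complex, and let $\alpha\in H^*(A_j\otimes M)$
satisfy $h_1\alpha=0$.  If $\xi\in H^*(N_r)$ and $2r+2<p$, then
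$\alpha^{\otimes(r+1)}\kappa(\xi)=0$.
\end{lemma}

\begin{proof}
By exactness, $\alpha=\partial\sigma$ for some $\sigma$ in
$H^*(N_1\otimes M)$.  Then
$\partial^{r+1}(\sigma^{\otimes(r+1)})=(r+1)!\,\alpha^{\otimes(r+1)}$,
while $\partial^{r+1}\xi=0$.  Integrating by parts $r+1$ times shows
that $\alpha^{\otimes(r+1)}\xi$ is in the image of $\partial$.  So it is
killed by $\kappa$.
\end{proof}

\subsection{Bounded classes}
Let $j\leq p$ be a function of $p$.  A \emph{bounded class} is a family,
indexed by the large primes, of fractions $V^{-k}\xi$.  Here
$\xi\in H^{s,T}(N_r)$, the numbers $s$ and $r$ are fixed, $k=O(p)$,
$T=O(p^3)$, and the residue of $\xi$ is $O(1)$.  We identify two bounded
classes if, for large $p$, they agree after multiplying by $V^{O(p)}$
and increasing $r$ by $O(1)$.

Bounded classes form a graded-commutative ring $\cN_j$ with a derivation
$\partial$.  The sequence $0\to A_{j-1}\to A_j\to A_1\to 0$ induces a
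long exact sequence relating $\cN_{j-1}$, $\cN_j$ and $\cN_1$.  The
classes $v_1$, $\tv$, $h_k$, $b_k$, $\theta$, $g$, $\zeta$ and $Z$ all
lie in $\cN_p$.

\section{A May spectral sequence}
\label{se:May}

Fix $\ell\leq p$ and $r<p$, and let
$R=\F_p[v_1,v_2^{\pm1},v_3,v_4]/(v_1^\ell)$.  Let $D(\ell,r)$ be the
cobar complex of the Hopf algebroid $(R,R[t_1,\ldots,t_4])$, with
coefficients in the polynomials of $z$-degree at most $r$.  In degrees
below $p^4$ no other generators of $BP_*BP$ occur.  So in those degrees
the cobar complex of $N_r$ maps to $D(\ell,r)$ whenever $j\geq\ell$.

Write $t_{ik}=t_i^{p^k}$ and $U=v_3^p$.  We assign filtrations as
follows, where $C_0$ is a large constant.
\[
\begin{array}{c|ccccccc}
x&t_{10}&t_{11}&t_{12}&t_{20}&t_{21}&t_{30}&v_3\\ \hline
\text{filtration}&p&5&p&3p&2p&5p&p
\end{array}
\]
\[
\begin{array}{c|ccccccc}
x&t_{13},\,U&t_{22},\,v_4&t_{31}&t_{40}&z&v_2&v_1\\ \hline
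\text{filtration}&p^2/4&p^2/2&p^2&2p^2&5&0&-C_0p^2
\end{array}
\]
Move all coefficients of a monomial to the left.  It is then a product
of these symbols in a unique way, if the exponents of the symbols in the
first table are less than $p$.  Its filtration is the sum of those of
its factors.  Let $F_aD(\ell,r)$ be the span of the monomials of
filtration at most $a$.  It is finite-dimensional in each bidegree.

The tables give two estimates.
\begin{enumerate}[(i)]
\item An $s$-cochain of degree $T$ without negative powers of $v_2$ has
filtration at most $14(s+1)p^2+2T/p$.  This holds even if the
contribution of $v_1$ is omitted.
\item The degree of each symbol other than $v_1$ and $v_2$ is at most
$5p$ times its filtration.  So when $\ell=1$, a cochain of degree
$O(p^3)$ and filtration $O(p^2)$ loses its negative powers of $v_2$ after
multiplication by $V^{O(p)}$.
\end{enumerate}

\begin{prop}
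\label{pr:E1}
For large $C_0$ this is a multiplicative filtration by subcomplexes.
Suppose that $a+\ell C_0p^2<p^3$ and $\ell+|\nu|\leq r\leq p/3$.  In
residue $\nu$, the $E_1$-term of $F_aD(\ell,r)$ is the part of
filtration at most $a$ in
\[ \F_p[v_1,v_2^{\pm1}]/(v_1^\ell)\otimes\Lambda(h_{10},h_{20},h_{21})
\otimes\F_p[b_{20},b_{30}]. \]
Here $h_{ik}=[t_{ik}]$ and $b_{ik}=[b(t_{ik})]$.  The elements $v_1$ and
$h_{10}$ have residue $1$, the element $b_{30}$ has residue $-1$, and
the other generators have residue $0$.
\end{prop}

\begin{proof}
For $x$ in the first table, the filtration of $x^p$ is less than $p$
times that of $x$.  So the filtration is multiplicative, and $x^p=0$ in
the associated graded ring.  By (i), we can choose $C_0$ so that every
term divisible by $v_1$, in the structure map of any symbol, has lower
filtration than that symbol.  The remaining terms are listed in
Section~\ref{se:formulas}.  None of them raises filtration, and the
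leading terms are
\begin{align*}
\eta_Rv_3&=v_3+v_2t_{12}-Vt_{10},&
\bar\Delta t_{30}&=v_2b(t_{11}),\\
\eta_RU&=U+Vt_{13},&
\bar\Delta t_{31}&=Vb(t_{12}),\\
\eta_Rv_4&=v_4+v_2t_{22},&
\bar\Delta t_{40}&=v_2b(t_{21}).
\end{align*}
Here $\bar\Delta$ is the reduced coproduct.  In the associated graded
object the other $t_{ik}$ are primitive, $v_1$ and $v_2$ are invariant,
and $dz=t_{11}$.

Now set $v_3=U=v_4=0$ on the left.  The first column shows that the
result is free over the right unit.  So by the change-of-rings theorem
we may set these elements to zero on both sides.  This gives
$t_{13}=t_{22}=0$ and $t_{12}=v_2^{p-1}t_{10}$.  What remains is a tensor
product of four Hopf algebras over $\F_p[v_1,v_2^{\pm1}]/(v_1^\ell)$.  The
first is generated by $t_{20}$ and contributes
$\Lambda(h_{20})\otimes\F_p[b_{20}]$.  The others are generated by the
pairs
\[ (x,y)=(t_{10},t_{31}),\qquad (t_{21},t_{40}),\qquad (t_{11},t_{30}), \]
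with $x^p=0$ and with $\bar\Delta y$ a unit multiple of $b(x)$.

For each pair, the span of the $x^ky^l$ with $k,l<p$ is dual to a
polynomial algebra on one generator $X$, truncated at $X^{p^2}$.  Its
cohomology is $\Lambda([x])\otimes\F_p[b(y)]$.  For the first two pairs,
both $y^p$ and $b(y)$ have filtration at least $p^3$.  By the hypothesis
on $a$, only $h_{10}$ and $h_{21}$ occur.  For the third pair $y^p=0$,
and $X$ acts on the coefficients as $d/dz$, with one Jordan block of
size $r+1$.  This pair contributes $\F_p[b_{30}]\otimes\{1,z^rh_{11}\}$.

Finally, the exponent of $b_{30}$ is less than $p/5$.  So the degree of
a monomial involving $z^rh_{11}$ is congruent modulo $p+1$ to an integer
between $-r-1-p/5$ and $\ell-r-1$.  None of these is congruent to $\nu$.
\end{proof}

\begin{remark}
\label{re:reps}
By (i), a bounded class lies in $F_aD(\ell,r)$ with $a=O(p^2)$.  Suppose
that its reduction modulo $v_1$ is detected by an element $x$ of the
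$E_1$-term.  Adjust that reduction by a coboundary so that its leading
term is $x$, and lift the coboundary.  By (i) and (ii), the terms
divisible by $v_1$ then have filtration at most $O(p^2)-C_0p^2$.  So for
large $C_0$ the class has a representative with leading term $x$, for
every $\ell$.  We use this for finitely many bounded classes, and we
enlarge $C_0$ accordingly.
\end{remark}

\begin{lemma}
\label{le:low}
\mbox{}
\begin{enumerate}[(a)]
\item Up to powers of $v_2$, the classes $h_0$, $g$, $\zeta$ and $Z$ are
detected by $h_{10}$, $h_{21}$, $h_{20}$ and $b_{20}$.
\item In residue $0$, the ring $\cN_1$ is spanned over
$\F_p[v_2^{\pm1}]$ by $g$ and $\zeta$ for $s=1$, and by $Z$ and
$\zeta g$ for $s=2$.
\item In $\cN_2$, if $\lambda v_1Z$ is a sum of products of
one-dimensional classes, then the scalar $\lambda$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The leading terms of $g$ and $\zeta_0$ are $t_{21}$ and $Vt_{20}$.  So (a)
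follows from \eqref{eq:zeta}.

Take $\ell\leq2$ and $a=O(p^2)$, and let $r$ be a large constant.  By
(a), the only generator of the $E_1$-term that is not yet known to be a
permanent cycle is $b_{30}$.  It does not occur for $s\leq1$.  For $s=2$
it does not occur when $(\ell,\nu)$ is $(1,0)$ or $(2,1)$.  In these
cases the monomials in $v_1$, $\tv^{\pm1}$, $h_0$, $g$, $\zeta$ and $Z$
therefore form a basis for the cohomology.  This proves (c).  Part (b)
follows after clearing denominators by (ii).
\end{proof}

\section{Computation of $\Ext$ in a range}
\label{se:comp}

We need a bounded class detected by $b_{30}$.  It must be defined modulo
$v_1^{j}$ with $j$ close to $p$, where Proposition~\ref{pr:E1} does not
apply.  We obtain it by dividing by $v_1$.

Write $\fo$ for the ideal $(h_0,h_2)$ of $\cN_j$.  It is nilpotent and
stable under $\partial$.

\begin{lemma}
\label{le:w}
The class $b_0$ is zero in $\cN_{p-1}$.  Choose $\gamma$ with
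$d\gamma=b_0$, and put
\[ \tw=w+zb_1-\gamma h_2. \]
Then $\tw$ is a cocycle, it is detected by $b_{20}$, and in $\cN_{p-1}$
\[ \partial\tw\equiv b_1,\qquad v_1\tw+\tv b_1\equiv 0 \pmod{\fo}. \]
\end{lemma}

\begin{proof}
Write $dv_2=v_1h_1+pt'$ modulo $(p^2,v_1^p)$.  Applying $d$ gives
$dt'=-h_0h_1-v_1b_0$ modulo $(p,v_1^p)$.  Hence
\[ d(t'-h_0z)=-v_1b_0, \]
and $-b_0$ is the image of $t'-h_0z$ under the connecting map
$\cN_1\to\cN_{p-1}$.  By Lemma~\ref{le:low}(b), the class of $t'-h_0z$ is
a linear combination of $v_2\zeta$ and $v_2V^{-1}g$.  These lift to
$\tv\zeta$ and $\tv V^{-1}g$ in $\cN_p$.  So $b_0=0$.

By \eqref{eq:dw}, $\tw$ is a cocycle.  We have
$\partial\tw=b_1-(\partial\gamma)h_2$, and $\partial\gamma$ is a cocycle.
This proves the first congruence.

For the second, note that $v_1t_2^p+v_2h_2$ is cohomologous to
$Vh_0+v_1\theta$ by \eqref{eq:v3}.  The Bockstein of the latter is
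$\theta h_0+h_0\theta+v_1\delta_0\theta=v_1\delta_0\theta$.  Integrally,
$dV=p\theta+v_1^px$ for a lift of $\theta$ and some cochain $x$, and
$d(v_1^p)\equiv p^2v_1^{p-1}h_0$ modulo $p^3$.  Applying $d$ shows that
$\delta_0\theta$ is divisible by $v_1^{p-1}$.  So the Bockstein is zero.
Computed directly, it is
\[ \delta_0(v_1t_2^p+v_2h_2)=h_0t_2^p+v_1w+t'h_2+v_2b_1. \]
Therefore $v_1\tw+\tv b_1=v_1w+v_2b_1-v_1\gamma h_2$ is cohomologous to
\[ -h_0g-(t'-h_0z+v_1\gamma)h_2. \]
The expression in parentheses is a cocycle, so this lies in $\fo$.

Finally, work modulo $v_1$.  In residue $-1$ the $E_1$-term vanishes for
$s=1$, and for $s=2$ it is spanned by $b_{30}$, of filtration $5p^2$.
Since $b_0$ has filtration $p^2$, we can change $\gamma$ by a coboundary
so that its filtration is at most $p^2$.  The leading term of $\tw$ is
then that of $w=W(t_2\otimes1,t_1\otimes t_1^p,1\otimes t_2)$, which is
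$b(t_{20})$.
\end{proof}

By Lemma~\ref{le:low}(b), $\tw=\lambda Z+\mu\zeta g$ in $\cN_1$ for some
scalars $\lambda$ and $\mu$.  So there is a class $B$ in $\cN_{p-2}$, of
degree $p^2+p-1$, with
\[ v_1B=\tw-\lambda Z-\mu\zeta g. \]
Put $\omega=\partial B$.

\begin{lemma}
\label{le:B}
\mbox{}
\begin{enumerate}[(a)]
\item $v_1\omega\equiv b_1$ and $v_1\partial\omega\equiv0$ modulo $\fo$.
\item Up to units, $\omega$ and $B$ are detected by $b_{20}$ and $b_{30}$.
\item $\tw+\tv\omega$ is nilpotent in $\cN_{p-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivation $\partial$ kills $Z$, $\zeta$ and $b_1$, and
$\partial g=h_2$.  Applying it twice to the definition of $B$ gives (a).

Put $x=\tw+\tv\omega$.  By (a) and Lemma~\ref{le:w}, $v_1x$ lies in
$\fo$.  Write $x=\lambda'Z+\mu'\zeta g$ in $\cN_1$.  Then
$v_1x=\lambda'v_1Z+\mu'v_1\zeta g$ in $\cN_2$, and
Lemma~\ref{le:low}(c) gives $\lambda'=0$.  So $\omega$, like $\tw$, is
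detected by a unit multiple of $b_{20}$.  It follows that $B$ is
non-zero modulo $v_1$.  It has residue $-1$, so it is detected by a unit
multiple of $b_{30}$.

In $\cN_{p-3}$ we can write $x=\mu'\zeta g+v_1x'$.  Then
$x^2=\mu'\zeta gx+x'v_1x$ lies in the nilpotent ideal $(\zeta,h_0,h_2)$.
\end{proof}

Now define the filtered algebra
\[ \cA_\ell=\F_p[v_1,\tv^{\pm1}]/(v_1^\ell)\otimes\Lambda(h_0,g,\zeta)
\otimes\F_p[\omega,B]. \]

\begin{prop}
\label{pr:free}
There is a constant $\epsilon_1>0$ with the following property.  Suppose
that $\ell,|\nu|\leq\epsilon_1p$, that $a\leq\epsilon_1p^3$, and that
$p/4\leq r\leq p/3$.  Then $H^*(F_aD(\ell,r))\cong F_a\cA_\ell$ in
residue $\nu$.  In this range the isomorphisms are compatible with
changes in $a$, $\ell$ and $r$.  Each bounded class acts as
multiplication by an element of $\cA_\ell$, and $\partial$ acts as a
derivation of $\cA_\ell$.
\end{prop}

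\begin{proof}
A monomial of filtration at most $a$ contains $O(\ell+a/p^2)$ factors
$\omega$ or $B$, each of $z$-degree $O(1)$.  Every power of $\tv$ has
$z$-degree less than $\ell$.  So the monomial is a cocycle in
$F_aD(\ell,r)$ once $r$ exceeds a fixed multiple of $\ell+|\nu|+a/p^2$.
By Lemmas~\ref{le:low} and~\ref{le:B} and Remark~\ref{re:reps}, the
leading terms of these monomials form a basis for the $E_1$-term.  Hence
the spectral sequence collapses.

Apply this with $a=O(p^2)$.  It shows that a bounded class equals a
polynomial in the generators already in $z$-degree $O(\ell)$.  Such an
equation can be multiplied by any monomial in the stated range without
reaching $z$-degree $p/4$.  This gives the claim about bounded classes.
The claim about $\partial$ then follows from the Leibniz rule.
\end{proof}

\begin{cor}
\label{co:quot}
The ideal $I=(h_0,g)$ of $\cA_\ell$ contains $\theta$ and $h_2$, and it
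is stable under $\partial$.  In
$\cA_\ell/I=\F_p[v_1,\tv^{\pm1},\omega,B]/(v_1^\ell)\otimes\Lambda(\zeta)$
we have
\[ b_1=v_1\omega,\qquad \partial\tv=-v_1,\qquad\partial B=\omega,\qquad
\partial\omega=\partial\zeta=0. \]
\end{cor}

\begin{proof}
The class $\theta$ has residue $0$, so it is a combination of $g$ and
$\zeta$ with no factor of $v_1$.  It vanishes modulo $v_1$, so it is
zero.  Then \eqref{eq:rho} shows that $h_2=\partial g$ lies in $I$.  The
rest follows from Lemma~\ref{le:B}(a).  For $\partial\omega$, use that
lemma in $\cA_{\ell+1}$ and reduce modulo $v_1^\ell$.
\end{proof}

\section{Differentials}
\label{se:diffs}

\subsection{A motivic complex with no room for differentials}
Let $K_1$ be the tensor product over $A_\infty$ of the cones on $b_0$ and
$b_1$.  The cone on a class of even cohomological degree is equivalent
to its own symmetric square, because $2$ is invertible.  So $K_1$ has a
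unital multiplication, which is natural for exact symmetric monoidal
functors.

Write $e_0$ and $e_1$ for the cells of $K_1$ with $de_k=b_k$.  The
cochain $w'=w+zb_1-b_1z$ does not involve $z$.  It differs from $w$ by
the pointwise product of $b_1$ with $h_1\otimes1+1\otimes h_1$.  By
\eqref{eq:dw},
\[ \bar w=w'-e_0h_2+e_1h_1 \]
is a cocycle in $K_1$.  Let $f$ be the self-map of $K_1$ given by
multiplication by $\bar w$, and let $K$ be the cone on $f$.

\begin{prop}
\label{pr:K}
The group $H^{s,T}(K)$ vanishes for $s>6+2T/p^3$.  Moreover, $K$ is the
image of a finite motivic spectrum.
\end{prop}

\begin{proof}
Filter $A_\infty$ by powers of $(v_1,v_2,\ldots)$.  The quotients are
comodules over $P_*=\F_p[t_1,t_2,\ldots]$, and they are built from copies
of $\F_p$ in non-negative degrees.  So it is enough to prove the
vanishing for $\Ext_{P_*}(\F_p,K\otimes_{A_\infty}\F_p)$.

Give $t_i^{p^k}$ the classical May filtration $2i-1$.  The $E_1$-term
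for $\F_p$ is $\Lambda(h_{ik})\otimes\F_p[b_{ik}]$
\cite[Section 3.2]{R}.  The cocycles $b_0$, $b_1$ and $\bar w$ have
leading terms $b_{10}$, $b_{11}$ and $b_{20}$.  Carry out the
construction of $K$ in filtered modules over the filtered cobar complex.
On associated graded objects it is the iterated cone on these three
classes.  So the $E_1$-term for $K$ is
\[ \Lambda(h_{ik})\otimes\F_p[\,b_{ik}\mid i+k\geq3\,]. \]
Apart from six exterior generators, every generator has degree at least
$p^3$.  This proves the vanishing.

The same argument shows that the cone on $b_0$ over $A_\infty$ has
$H^{s,T}=0$ for $s>3+2T/p^2$.  The class $b_0$ lifts to the motivic
sphere by Lemma~\ref{le:lift}, since $H^{s,T}(BP_*)=0$ for $s>T$.  So
that cone is realized.  The maps $b_1$ and $f$ have degree $O(p^2)$, and
they are self-maps of objects built from at most two copies of it.  By
the vanishing just noted, Lemma~\ref{le:lift} applies to the
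endomorphism objects.  So both maps lift.
\end{proof}

Let $\chi\colon S^{0,0}\to\Omega$ be the cofiber of the evaluation map
$K\wedge DK\to S^{0,0}$.  We use the same letters for the algebraic
images, and we write $\chi^k$ for the $k$th tensor power.  The
evaluation map splits after tensoring with $K$, so $K\otimes\chi$ is
null.

\begin{thm}
\label{th:survive}
There is a constant $\epsilon_2>0$ with the following property.  Let
$y\in H^{s,T}(BP_*)$ with $T\leq\epsilon_2p^4$.  If $\chi^ky=0$ for some
$k\leq\epsilon_2p$, then $y$ is a permanent cycle in the Adams--Novikov
spectral sequence.
\end{thm}

\begin{proof}
Let $Y$ be the motivic fiber of $\chi^k$.  Then $y$ lifts to
$H^{s,T}(\bar Y)$.  The spectrum $Y$ has a filtration with quotients
$K\wedge DK\wedge\Omega^{\wedge l}$ for $l<k$.  So $\bar Y$ is built from
copies of $K$, shifted by $O(k)$ in cohomological degree and by
$O(kp^2)$ in degree.  By Proposition~\ref{pr:K},
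\[ H^{s',T'}(\bar Y)=0\quad\text{for}\quad s'>O(k)+2T'/p^3. \]
If $\epsilon_2$ is small, this covers $(s',T')=(s+1+lq,T+l)$ for every
$l\geq1$.  By Lemma~\ref{le:lift} our class lifts to $\pi_{*,*}(Y)$.  Its
image in the motivic sphere lifts $y$.
\end{proof}

\subsection{The class $h_1$ is killed by a power of $\chi$}
The next result allows us to apply Theorem~\ref{th:survive} to the image
of $\kappa$.  It is important that the constant does not depend on $p$.

\begin{prop}
\label{pr:h1}
There is a constant $C$ such that $V^{Cp}\chi^Ch_1=0$ in
$H^*(A_{p-3}\otimes\Omega^{\otimes C})$ for every large $p$.
\end{prop}

\begin{proof}
For each $p$, take the stable symmetric monoidal $\infty$-category of
perfect complexes of comodules over $A_{p-3}$.  Form the product of these
categories over all $p$, and ignore finite sets of primes.  Let $\cQ$ be
the Verdier quotient by the thick tensor ideal generated by
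$K\otimes_{BP_*}A_{p-3}$ and the cones on $V^k$ with $k=O(p)$.  Every
non-zero integer is invertible in $\cQ$.

Each generator of this ideal is killed by a map of the form
$V^{Cp}\chi^C$.  The same is then true of every object in the ideal.  A
map is zero in $\cQ$ only if it factors through such an object.  So it is
enough to show that $h_1=0$ in $\cQ$.

Let $N$ be the colimit of the $N_r$ over constant $r$.  This is a
commutative algebra in $\mathrm{Ind}(\cQ)$.  Its cohomology ring $\cT$ is
a $\Q$-algebra on which $\partial$ is locally nilpotent, and it receives
a map from $\cN_{p-3}$.  Since $\kappa(1)=\pm h_1$, it is enough by
\eqref{eq:les} to show that $\partial$ is surjective on $\cT$.

We first show that $\omega$ is a unit in $\cT$.  By Lemma~\ref{le:B}, the
classes $b_1$ and $\tw$ act nilpotently on the cone $N/\omega$.  So do
$p$, $b_0$ and $h_2$.  In $K_1\otimes_{A_\infty}N$ we have
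\[ \bar w+d(e_1z)=\tw+(\gamma-e_0)h_2, \]
and $\gamma-e_0$ is a cocycle.  So on this module $f$ is the sum of $\tw$
and a multiple of $h_2$.  Hence $f$ is nilpotent on
$K_1\otimes_{A_\infty}N/\omega$.  It is then nilpotent on
$K_1\otimes_{BP_*}N/\omega$, which is naturally an extension of two
shifts of that object.  But the cone on $f$ is zero in $\cQ$, so
$K_1\otimes_{BP_*}N/\omega=0$.  This object is obtained from $N/\omega$
by taking cones on the nilpotent maps $p$, $b_0$ and $b_1$.  It follows
that $N/\omega=0$.

In a $\Q$-algebra, a derivation preserves the nilradical and the minimal
primes.  A locally nilpotent derivation of a domain of characteristic
zero kills all units.  So $\partial\omega$ is nilpotent, and
$\sigma=B/\omega$ satisfies $\partial\sigma=1+\rho$ with $\rho$
nilpotent.  The elements $\partial^k\rho$ generate a nilpotent ideal
$\mathfrak{n}$ that is stable under $\partial$.  For
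$\xi\in\mathfrak{n}^l$ we have
\[ \partial\Bigl(\sum_{k\geq0}
\frac{(-1)^k\sigma^{k+1}\partial^k\xi}{(k+1)!}\Bigr)\equiv\xi
\pmod{\mathfrak{n}^{l+1}}. \]
Descending induction on $l$ shows that $\partial$ is surjective.
\end{proof}

\section{An application to classical topology}
\label{se:appl}

Let $\delta_1\colon H^s(A_p)\to H^{s+1}(A_\infty)$ be the connecting map
for $v_1^p$.  Let $\beta\colon H^s(A_p)\to H^{s+2}(BP_*)$ be its
composite with the connecting map for $p$.  A bar denotes reduction to
$H^*(A_p)$.  Then $\bar\delta_1$ is a $v_1$-linear derivation with
$\bar\delta_1V=h_2$, and $\bar\beta=\delta_0\bar\delta_1$.

\begin{proof}[Proof of Theorem~\ref{th:family}]
Choose $\epsilon$ small compared with $\epsilon_1$ and $\epsilon_2$, and
then choose $\delta$ small compared with $\epsilon$.

\emph{The class.}  The product $\zeta^i\tv^mB^c$ has $z$-degree
$r_0=O(\delta p)$ and denominator $V^{O(\delta p^2)}$.  So the class
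$v_1^{e-3}V^{u-c-2}\kappa(\zeta^i\tv^mB^c)$ is defined in
$H^*(A_{p-3})$.  Let
\[ x=v_1^eV^{u-c-2}\kappa(\zeta^i\tv^mB^c) \]
be its image under $v_1^3\colon A_{p-3}\to A_p$, and put
\[ y=2\beta(V)\beta(Vx)-\beta(V^2)\beta(x). \]
The map $\kappa$ raises degrees by $p$, and $\beta$ lowers them by $p$.
Adding up degrees shows that $y$ lies in $H^{s,T}(BP_*)$, with $s$ and
$T$ as in the theorem.

\emph{Survival.}  By Proposition~\ref{pr:h1}, Lemma~\ref{le:parts}
applies with $\alpha=V^{Cp}\chi^C$.  The resulting power of $V$ has
exponent $O(\delta p^2)$, so it is absorbed by $V^{u-c-2}$.  Hence
$\chi^kx=0$ with $k=C(r_0+1)=O(\delta p)$.  Connecting maps commute with
$\chi^k$, so $\chi^ky=0$.  Since $T\leq2\epsilon p^4$,
Theorem~\ref{th:survive} shows that $y$ is a permanent cycle.  It is not
hit by a differential, because $s<2p-1$.

\emph{Non-vanishing.}  The Leibniz rule gives $\bar\beta(V)=b_1$ and
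\[ \bar\beta(V^2)=2Vb_1+2\theta h_2,\qquad
\bar\beta(Vx)=V\bar\beta x+\theta\bar\delta_1x+b_1x-h_2\delta_0x. \]
Therefore
\begin{equation}
\label{eq:y}
\tfrac12\bar y=b_1^2x+b_1\theta\,\bar\delta_1x-b_1h_2\,\delta_0x
-\theta h_2\,\bar\beta x.
\end{equation}
Lemma~\ref{le:parts} with $\alpha=v_1$ shows that $v_1^{r_0+1}x=0$.  So
$v_1^{r_0+2}$ kills each of $\bar\delta_1x$, $\delta_0x$ and
$\bar\beta x$.

Put $\ell=e+5$, $\ell'=\ell+r_0+2$ and $r=\lfloor p/3\rfloor$.  All of
these classes have residue $O(\delta p)$.  By estimate (i) of
Section~\ref{se:May}, the classes and the relations among them are
represented in filtration $a=O(\epsilon p^3)$.  So we are in the range of
Proposition~\ref{pr:free}.  The sequence \eqref{eq:les} remains exact for
the filtered complexes, since $\partial$ maps $F_aD(\ell,r)$ onto
$F_{a-5}D(\ell,r-1)$ with kernel $F_aD(\ell,0)$.

An element of $\cA_{\ell'}$ that is killed by $v_1^{r_0+2}$ maps to zero
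in $\cA_\ell$.  Hence, in $H^*(F_aD(\ell,0))$, the classes
$\bar\delta_1x$, $\delta_0x$ and $\bar\beta x$ lie in the image of
$\kappa$.  By \eqref{eq:y} and Corollary~\ref{co:quot}, the image of
$y/2$ in this group is $\kappa(\xi)$, where
\[ \xi\equiv\pm\zeta^iv_1^{e+2}\omega^2\tv^{m'}B^c\pmod I,
\qquad m'=m+p(u-c-2). \]
It remains to show that this monomial is not in the image of $\partial$
on $\cA_\ell/I$.

The residue and the cohomological degree leave one free parameter in a
monomial.  Omitting the factor $\zeta^i$, the monomials in the bidegree
of $\xi$ are
\[ P_k=v_1^{e+2-k}\omega^{2+k}\tv^{m'+k}B^{c-k},\qquad -2\leq k\leq e+2. \]
The monomials in the source of $\partial$ are
\[ Q_k=v_1^{e+1-k}\omega^{2+k}\tv^{m'+1+k}B^{c-k},\qquad -2\leq k\leq e+1. \]
By Corollary~\ref{co:quot},
\[ \partial Q_k=-(m+1+k)P_k+(c-k)P_{k+1}. \]
Since $m\geq2$ and $e\leq c-2$, the integers $m+1+k$ and $c-k$ lie
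between $1$ and $p-1$.  So there is a linear functional that kills every
$\partial Q_k$ and is non-zero on every $P_k$.  In particular, $P_0$ is
not in the image of $\partial$.  Thus $y\neq0$.
\end{proof}

\subsection{Varying the prime}
For a fixed stem, the hypotheses of Theorem~\ref{th:family} are
conditions on three fractional parts.  They hold for many primes because
of the following lemma.

\begin{lemma}
\label{le:equi}
Let $X$ and $P$ tend to infinity with $X\asymp P^5$.  As $p$ runs over
the primes in $(P,2P]$, the points
\[ \Bigl(\frac{X}{p-1},\ \frac{X}{p^2-1},\ \frac{X}{p^3-p}\Bigr) \]
become equidistributed modulo $1$.
\end{lemma}

\begin{proof}
Fix a non-zero integral combination $\phi(x)$ of $X/(x-1)$, $X/(x^2-1)$
and $X/(x^3-x)$.  By Weyl's criterion and partial summation, it is enough
to save a power of $P$ in the sum of $\Lambda(k)e^{2\pi i\phi(k)}$ over
any subinterval of $(P,2P]$.  Here $\Lambda$ is the von Mangoldt
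function.

The fixed rational function $\phi/X$ vanishes at infinity to some order
$d\in\{1,2,3\}$.  Put $F=XP^{-d}$, so that $P^2\ll F\ll P^4$.  For each
fixed $l$, the function $G_l(x)=x^l\phi^{(l)}(x)$ satisfies
$|G_l|\asymp F$ and $|G_l'|\asymp F/P$ on $[P,2P]$.

We use van der Corput's estimate \cite[Theorem 2.9]{GK} in the following
form.  Suppose that $|\psi^{(l)}|\asymp F'L^{-l}$ for $1\leq l\leq14$ on
a subinterval of $(L,2L]$, and that $F'\ll L^{12}$.  Then the sum of
$e^{2\pi i\psi(k)}$ over that interval is $O(L^{1-\eta}+L/F')$, for an
absolute constant $\eta>0$.

Apply Vaughan's identity \cite[Section 13.4]{IK} with both parameters
equal to $P^{1/3}$.  It reduces the problem to sums
\[ \sum_{j\sim M}\sum_{k\sim L}\alpha_j\beta_k\,e^{2\pi i\phi(jk)} \]
with $ML\asymp P$ and coefficients of size $P^{o(1)}$, where $jk$ is
restricted to an interval.  In the first type, $L\gg P^{1/3}$ and
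$\beta_k$ is $1$ or $\log k$.  The estimate then applies to
$\psi(k)=\phi(jk)$ with $F'=F$.  In the second type, both $L$ and $M$ are
$\gg P^{1/3}$.  Apply the Cauchy--Schwarz inequality in $k$.  The diagonal
terms save a factor of $M$.  The other terms involve
$\psi(k)=\phi(j_1k)-\phi(j_2k)$, for which
\[ \psi^{(l)}(k)=k^{-l}\bigl(G_l(j_1k)-G_l(j_2k)\bigr). \]
The estimate applies with $F'=F|j_1-j_2|/M\gg P$.  Both types save a
power of $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Choose $i\in\{0,1\}$ so that $X=(n+5+i)/2$ is an integer, and put
$P=(n/\epsilon)^{1/5}$.  For each prime $p$ in $(P,2P]$ there is a unique
expression
\[ X=-c-(p-1)k+(p^2-1)(m-1)+(p^3-p)u \]
with $0\leq c<p-1$, $0\leq k\leq p$ and $1\leq m\leq p$.  Put
$e=c-k-1$.  Then $n=qT-s$, with $s$ and $T$ as in
Theorem~\ref{th:family}.  Up to an error $o(1)$, the ratio $u/p^2$ lies
between $\epsilon/64$ and $\epsilon/2$.  Modulo $1$,
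\[ \Bigl(\frac{-X}{p-1},\ \frac{-X}{p^2-1},\ \frac{X}{p^3-p}\Bigr)
\equiv\Bigl(\frac cp,\ \frac kp,\ \frac mp\Bigr)+O(1/p). \]
By Lemma~\ref{le:equi}, for a fixed positive proportion of the primes
this point lies in the box
\[ (2\delta/3,5\delta/6)\times(\delta/6,\delta/3)\times
(\delta/3,2\delta/3). \]
For those primes all the hypotheses of Theorem~\ref{th:family} hold.  So
$\pi_n$ contains a non-zero $p$-primary element of Adams--Novikov
filtration greater than $1$.  At an odd prime the image of $J$ is
detected in filtration $1$ \cite[Section 5.3]{R}.  Hence $p$ divides the
order of $\coker J_n$.  By the prime number theorem there are
$\gg P/\log P$ such primes, and each of them exceeds $P$.
\end{proof}

\subsection{Future directions}
Our method gives one element for each pair consisting of a prime and a
stem.  Any approach to the growth conjectured in \cite{Bu} must give
many more.

\begin{ques}
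Show that the minimal number of generators of $\pi_n$ tends to infinity
with $n$.
\end{ques}

\begin{ques}
For a fixed prime $p$, decide whether the $p$-primary part of $\pi_n$ is
non-zero for every large $n$.
\end{ques}

\end{document}
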